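\documentclass[12pt]{article}
\usepackage{amsmath}\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\rf}[1]{(\ref{#1})}
\def\C{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\g{\mathbf{g}}
\def\h{\mathbf{h}}
\def\n{\mathbf{n}}
\def\G{\mathcal{G}}
\def\O{\mathcal{O}}
\def\X{\mathcal{X}}
\def\E{\mathcal{E}}
\def\Lag{\mathcal{Z}}
\def\U{\operatorname{U}}
\def\la{\lambda}
\def\ve{\varepsilon}
\def\qed{\hfill$\square$}

\begin{document}
\begin{center}
{\Large\bf Diagonal reduction and Fuchsian systems\\[.3em] with trivial monodromy}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vskip .2cm
\begin{abstract}
\noindent Let $\g$ be a simple Lie algebra of type $A$, $D$ or $E$. We prove that a tensor product of irreducible $\g$-modules contains an invariant if and only if the highest weights are, up to conjugation, the residues of a Fuchsian system with trivial monodromy. It follows that every such product has a least component, that the occurrence of components is functorial in the group, and that saturation holds up to an error bounded by $\rho$.
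\end{abstract}

\section{Introduction}

Reduction algebras go back to Mickelsson \cite{M}. They act on the vectors of a module which are highest for a reductive subalgebra, and they serve to decompose this module, see \cite{Zh}. The diagonal reduction algebra does this for a tensor product $V_\la\otimes V_\mu$ of irreducible representations of a Lie algebra $\g$. The first thing one wants to know about the space on which it acts is its set of weights, that is, the list of components of the product.

Crystal bases compute each multiplicity but say little about the shape of this set. For $\mathbf{gl}_n$ it is described by linear inequalities, due to the saturation theorem \cite{KT}. For general $\g$ the inequalities describe it after a rescaling of the weights \cite{KM}. Several families of components have been found, each by its own method: the least component of a product of two factors \cite{PRV}, the components predicted by the PRV conjecture \cite{Ku1,Ma}, the root components \cite{Ku2} and their generalizations \cite{MPR}. See \cite{BJ} for recent work.

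Khoroshkin and Ogievetsky \cite{KO} arranged the generators of the diagonal reduction algebra of $\mathbf{gl}_n$ into two matrices $\mathrm{L}$ and $\mathrm{L}'$. Each satisfies the reflection equation, and their sum is a diagonal matrix $\mathrm{H}$ made of Cartan generators. In the classical limit $\mathrm{L}$, $\mathrm{L}'$ and $-\mathrm{H}$ become three matrices with zero sum and prescribed spectra, that is, the residues of a Fuchsian system on the projective line. We show that the monodromy of such systems decides which weights occur.

Our main result is Theorem \ref{main}. Let $\g$ be simple and simply laced, and regard weights as elements of the Cartan subalgebra. Then $V_{\la_1}\otimes\dots\otimes V_{\la_k}$ contains a nonzero invariant if and only if there is a system
\begin{equation}\label{fuchs}
\frac{dY}{dt}=\sum_{j=1}^k\frac{A_j}{t-z_j}\,Y\ ,\qquad \sum_{j=1}^k A_j=0\ ,\qquad A_j\ \text{conjugate to}\ \la_j\ ,
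\end{equation}
with trivial monodromy. The weights are neither shifted nor rescaled.

For the proof we interpret such a system as a trivialization of a certain bundle on $\PP^1$, see Section \ref{secfuchs}. The obstruction to triviality is a theta function of level one, and it is an invariant of the tensor product. The essential step, Lemma \ref{key}, shows that this particular invariant is nonzero as soon as any invariant exists. Its coefficients turn out to be degrees of projective varieties built from quiver Grassmannians.

The criterion has three consequences, uniform in the type. First, a product of any number of irreducible modules has a component which lies below all the others in the dominance order, see Section \ref{secleast}. For two factors this is the theorem of \cite{PRV}. Second, invariants are transferred along every homomorphism of simply laced reductive groups, see Section \ref{secfunct}. Belkale and Kiers asked when such a transfer holds, in the appendix to \cite{Ki}; the simply laced case of the PRV conjecture is the transfer from a maximal torus. Third, if some multiple of $(\la_1,\dots,\la_k)$ admits an invariant, then the product itself contains a module whose highest weight is a sum of distinct fundamental weights, see Section \ref{secsat}.

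In type $A$ these consequences can be approached through saturation, and our theta function is a relative of the determinants used in \cite{DW,Be}. Also in type $A$, level one conformal blocks were related to equivariant classes of quiver varieties in \cite{ZJ}. A different link with differential equations is provided by the Bethe ansatz, where multiplicities count opers with trivial monodromy \cite{R}. Opers live on a fixed unstable bundle and their exponents are shifted by $\rho$, while the systems \rf{fuchs} live on the trivial bundle.

We do not prove the saturation conjecture of Kapovich and Millson \cite{KM0} for simply laced groups. Section \ref{secsat} explains what separates our result from it.

\section{Reduction algebras and the basic representation}\label{secprel}

In this section we fix the notation and state the known results which we use. Throughout, $\g=\n_-\oplus\h\oplus\n_+$ is a complex simple Lie algebra of type $A$, $D$ or $E$, with simple roots $\alpha_i$, fundamental weights $\omega_i$ and Weyl group $W$; $\rho=\sum_i\omega_i$. We identify $\h$ with $\h^*$ by the invariant form for which $(\alpha_i,\alpha_i)=2$. Let $G$ be the adjoint group, $B$ its Borel subgroup and $X=G/B$. The weight lattice $P$ is then the lattice of cocharacters of the maximal torus of $G$; we write them as $t\mapsto t^\la$. We denote by $\bar\la$ the dominant weight in $W\la$ and put $\la^*=\overline{-\la}$. The relation $\xi\leq\kappa$ means that $\kappa-\xi$ is a sum of positive roots.

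\vskip .2cm
\noindent{\bf 1.} For a dominant weight $\la$ let $V_\la$ be the irreducible module with highest weight $\la$. The step operators of the diagonal reduction of $\U(\g)^{\otimes k}$ act on the space
$$V^+=(V_{\la_1}\otimes\dots\otimes V_{\la_k})^{\n_+}$$
of highest weight vectors. We denote the set of weights of $V^+$ by $\Sigma(\la_1,\dots,\la_k)$. A dominant weight $\nu$ belongs to this set if and only if $0\in\Sigma(\la_1,\dots,\la_k,\nu^*)$.

\vskip .2cm
\noindent{\bf 2.} Put $\G=G((t))$, $\G_+=G[[t]]$ and $\G_-=G[t^{-1}]$. A principal $G$-bundle on $\PP^1$ has a section $\Psi_-$ outside the point $t=0$ and a section $\Psi_+$ near this point; we call such sections frames. The bundle is determined by the double coset of $\Psi_-^{-1}\Psi_+$ in $\G_-\backslash\G/\G_+$. This coset contains $t^{-\xi}$ for a unique dominant $\xi$, the {\it type} of the bundle. The vector bundle associated with a $G$-module is then the sum of the line bundles $\O((\eta,\xi))$ over the weights $\eta$ of the module. In a family the type is constant on a dense open subset, and triviality is an open condition. We have
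\begin{equation}\label{cells}
\G_+t^{-\kappa}\G_+\subset\bigcup_{\xi\leq\kappa}\G_-t^{-\xi}\G_+\qquad\text{for dominant}\ \kappa\ .
\end{equation}

Let $L$ be the sum of the integrable irreducible level one modules over the affinization of $\g$, in the realization of \cite{FK}. It is the sum of Fock spaces with vacuum vectors $e^\kappa$, $\kappa\in P$. The vector $e^\kappa$ has weight $\kappa$ and energy $(\kappa,\kappa)/2$, and it spans the subspace with this weight and energy. An element $x\otimes t^m$ lowers the energy by $m$. We write $\langle\kappa|v\rangle$ for the coefficient of $e^\kappa$ in $v\in L$. For dominant $\mu$ we have $\U(\g)e^\mu=V_\mu$.

The group $\G$ acts projectively on the summands of $L$, permuting them. This embeds the affine Grassmannian $\G/\G_+$ in such a way that $t^{-\kappa}$ goes to the line $\C e^\kappa$. The coordinate $\langle 0|$ is nonzero exactly on the big cell $\G_-\G_+/\G_+$, see \cite{Ku3}. Translating by $t^{-\kappa}$ we get
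\begin{equation}\label{bigcell}
\langle\kappa|\gamma e^\mu\rangle\neq0\quad\Longleftrightarrow\quad t^{\kappa}\gamma\, t^{-\mu}\in\G_-\G_+\ ,\qquad \gamma\in\G\ .
\end{equation}
In the connected component of the trivial bundle in the moduli stack of $G$-bundles on $\PP^1$, the nontrivial bundles form an effective Cartier divisor $\Theta$. For any choice of the point $t=0$, its pull-back to the neutral component of $\G/\G_+$ is defined by the equation $\langle0|\,\cdot\,\rangle=0$, see \cite{LS,Fa}.

\vskip .2cm
\noindent{\bf 3.} Let $\Pi$ be the preprojective algebra of the Dynkin diagram of $\g$. It is finite dimensional. For a dominant weight $\mu$ let $I_\mu$ be the injective $\Pi$-module whose socle has dimension $(\mu,\alpha_i)$ at the vertex $i$. For $\beta=\sum_i b_i\alpha_i$ denote by $\Lag(\beta,\mu)$ the projective variety of submodules $M\subset I_\mu$ with $\dim M_i=b_i$. This is Nakajima's Lagrangian quiver variety \cite{N1,Lu,ST}. If nonempty, it has pure dimension
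\begin{equation}\label{dim}
d=(\mu,\beta)-\tfrac12(\beta,\beta)=\tfrac12(\mu,\mu)-\tfrac12(\mu-\beta,\mu-\beta)\ .
\end{equation}
The spaces $M_i$ form vector bundles on it, denoted by the same symbols. We need two facts.

(a) The irreducible components of the varieties $\Lag(\beta,\mu)$ form the crystal of $V_\mu$, see \cite{N1,Sa}. A component $Z$ of $\Lag(\beta,\mu)$ has weight $\mu-\beta$, and $\ve_i(Z)$ is the dimension, at the vertex $i$, of $M/\operatorname{rad}M$ for a general $M\in Z$. By the tensor product rule for crystals, a dominant weight $\nu=\la+\mu-\beta$ belongs to $\Sigma(\la,\mu)$ if and only if $\Lag(\beta,\mu)$ has a component with $\ve_i(Z)\leq(\la,\alpha_i)$ for all $i$.

(b) The current algebra $\g[t]$ acts on $\bigoplus_\beta H_*(\Lag(\beta,\mu),\C)$, see \cite{V}. The group $H_{2d-2m}(\Lag(\beta,\mu))$ has weight $\mu-\beta$ and degree $m$. For $h\in\h$ and $m\geq1$ the element $h\otimes t^m$ acts as the cap product with
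\begin{equation}\label{cartan}
-\sum_i(h,\alpha_i)\,p_m(M_i)\ ,
\end{equation}
where $p_m$ is the sum of the $m$-th powers of the Chern roots. (Other conventions differ by $t\mapsto-t$, which is immaterial for us.) This graded module is the local Weyl module of highest weight $\mu$, see \cite{N2,KN}. By \cite{FL} it is therefore isomorphic to the Demazure module $\U(\g[t])e^\mu\subset L$. The isomorphism sends the part of degree $m$ to the part of energy $(\mu,\mu)/2-m$. In particular, the fundamental classes of the components become vectors of $V_\mu=\U(\g)e^\mu$.

\section{Fuchsian systems}\label{secfuchs}

\subsection{Flat modifications}

Fix dominant weights $\la_1,\dots,\la_k$. A Fuchsian system with {\it exponents} $\la_j$ at distinct points $z_j\in\PP^1$ is an equation $dY=AY$ for a $G$-valued function $Y$. Here $A$ is a $\g$-valued one-form with at most simple poles, located at the points $z_j$, and the residue at $z_j$ is conjugate to $\la_j$. If all the points are finite, this is the system \rf{fuchs}. We call the tuple $(\la_1,\dots,\la_k)$ {\it solvable} if for some points $z_j$ there is such a system with trivial monodromy.

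Let $t_j$ be a local coordinate at $z_j$ and let $g_j\in G$. Take the trivial bundle on $\PP^1\setminus\{z_1,\dots,z_k\}$ and extend it to $\PP^1$ by declaring $g_jt_j^{-\la_j}$ to be a frame near $z_j$. We call the resulting bundle $E(z,g)$ a {\it flat modification}. It does not depend on the coordinates $t_j$. Since $t^{\la_j}Bt^{-\la_j}\subset\G_+$, it depends only on the flags $g_jB$. We thus obtain a family of bundles parametrized by the irreducible variety $\X$ of all configurations of $k$ distinct points and $k$ flags. The elements $g_j$ are constant, so the flags are horizontal for the trivial connection.

A global frame of $E(z,g)$ is a rational $G$-valued function $\Psi$, regular outside the points $z_j$, such that
\begin{equation}\label{frame}
\Psi=g_j\,t_j^{-\la_j}\,h_j\quad\text{near}\ z_j\ ,\qquad h_j\ \text{regular at}\ z_j\ .
\end{equation}
Regularity always means that the function extends with values in $G$.

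\begin{lem}\label{lemRH}
A Fuchsian system with exponents $\la_j$ at the points $z_j$ and with trivial monodromy exists if and only if $E(z,g)$ is trivial for some $g$.
\end{lem}
{\it Proof.} Let $\Psi$ satisfy \rf{frame} and put $Y=\Psi^{-1}$. The form $dY\,Y^{-1}$ has at most a simple pole at $z_j$, with residue $\operatorname{Ad}(h_j(z_j)^{-1})\la_j$.

Conversely, by the normal form at a simple pole (see e.g.\ \cite{BV}), a solution can be written near $z_j$ as $Y=h_j^{-1}\,t_j^{\la_j}\exp(C_j\log t_j)\,g_j^{-1}$, with $h_j$ regular and $C_j$ nilpotent. The local monodromy is conjugate to $\exp(2\pi iC_j)$. If the monodromy is trivial, then all $C_j$ vanish, and $\Psi=Y^{-1}$ is rational and satisfies \rf{frame}. \qed

\vskip .2cm
Consequently, a tuple is solvable if and only if $E(z,g)$ is trivial on a dense open subset of $\X$.

\subsection{Theta divisor}

\begin{prop}\label{theta}
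If the tuple $(\la_1,\dots,\la_k)$ is solvable, then $0\in\Sigma(\la_1,\dots,\la_k)$.
\end{prop}
{\it Proof.} Fix points $z_j$ for which some $E(z,g)$ is trivial. The pull-back $D$ of $\Theta$ to the variety $X^k$ of flags is then an effective divisor, possibly zero. It is stable under the diagonal action of $G$, which does not change the isomorphism class of $E(z,g)$.

We find the class of $D$. Fix all flags except the $j$-th one, and let $t$ be a coordinate on $\PP^1$ vanishing at $z_j$. Outside $z_j$ the bundle does not depend on $g_j$; choose a frame $\Psi_-$ there. Then $E(z,g)$ corresponds to the point $\Psi_-^{-1}g_jt^{-\la_j}$ of $\G/\G_+$, that is, to the line spanned by $\Psi_-^{-1}g_je^{\la_j}$. Up to a fixed linear transformation this is the standard map $X\to\PP(V_{\la_j})$. Hence $\O(D)$ restricts on the $j$-th factor to the line bundle with the space of sections $V_{\la_j}^*$.

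A line bundle on $X^k$ is determined by these restrictions. The equation of $D$ is therefore a nonzero vector of $V_{\la_1}^*\otimes\dots\otimes V_{\la_k}^*$ which spans a $\g$-stable line. This vector is invariant. \qed

\subsection{Gluing}

The next lemma is the usual sewing of two projective lines at a node.

\begin{lem}\label{glue}
If the tuples $(\la_1,\dots,\la_m,\kappa^*)$ and $(\kappa,\mu_1,\dots,\mu_l)$ are solvable, then so is $(\la_1,\dots,\la_m,\mu_1,\dots,\mu_l)$.
\end{lem}
{\it Proof.} Let $\Psi_1$ and $\Psi_2$ be frames for the two tuples. Place the exponent $\kappa^*$ of $\Psi_1$ at infinity and the exponent $\kappa$ of $\Psi_2$ at the origin. The weight $-\kappa^*$ is conjugate to $\kappa$, so after multiplication by constants on the left we have
$$\Psi_1(t)=t^{-\kappa}h_1(1/t)\ ,\qquad \Psi_2(t)=t^{-\kappa}h_2(t)\ ,$$
with $h_1$ and $h_2$ regular at zero. For $\epsilon\neq0$ put
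$$\Psi^\epsilon(t)=\epsilon^{-\kappa}\,\Psi_1(t/\epsilon)=t^{-\kappa}h_1(\epsilon/t)\ .$$
Choose $r$ so that $\Psi_2$ is regular for $0<|t|\leq r$. For small $\epsilon$ the finite marked points of $\Psi^\epsilon$ lie in the disc $|t|<r/2$, and $\Psi^\epsilon$ has the form \rf{frame} at each of them. So there is a flat modification, with exponents $\la_1,\dots,\la_m,\mu_1,\dots,\mu_l$, which has the frame $\Psi^\epsilon$ for $|t|<r$ and the frame $\Psi_2$ for $|t|>r/2$. Its transition function is
$$\Psi_2^{-1}\Psi^\epsilon=h_2(t)^{-1}h_1(\epsilon/t)\ .$$
This function is holomorphic in $\epsilon$, including $\epsilon=0$. At $\epsilon=0$ it extends to the disc $|t|<r$ and defines the trivial bundle. Hence the bundle is trivial for small $\epsilon$. \qed

\section{Weights of the diagonal reduction}

\subsection{Monodromy criterion}

\begin{thm}\label{main}
Let $\g$ be a simple Lie algebra of type $A$, $D$ or $E$, and let $\la_1,\dots,\la_k$ be dominant weights. The following conditions are equivalent.
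\begin{itemize}
\item[(i)] The module $V_{\la_1}\otimes\dots\otimes V_{\la_k}$ contains a nonzero invariant.
\item[(ii)] There is a Fuchsian system with exponents $\la_1,\dots,\la_k$ and trivial monodromy.
\item[(iii)] The bundle $E(z,g)$ is trivial for general points $z_j$ and general flags $g_jB$.
\end{itemize}
\end{thm}

The proof rests on the results of Section \ref{secfuchs} and on the following statement about the module $L$.

\begin{lem}\label{key}
Let $\nu\in\Sigma(\la,\mu)$. Then the linear form
\begin{equation}\label{form}
u\ \longmapsto\ \langle\nu-\la|\,(1-t)^{\la}\,u\rangle
\end{equation}
does not vanish on $V_\mu=\U(\g)e^\mu$.
\end{lem}
Here the loop $(1-t)^\la\in\G_+$ acts on $L$ by the operator $\exp\bigl(-\sum_{m\geq1}\la\otimes t^m/m\bigr)$.

\vskip .2cm
\noindent{\it Proof} of Theorem \ref{main}. Conditions (ii) and (iii) are equivalent by Lemma \ref{lemRH}, and they imply (i) by Proposition \ref{theta}. Assume (i).

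Let first $k=3$, and write the weights as $\mu,\la,\nu^*$, so that $\nu\in\Sigma(\la,\mu)$. The orbit of $e^\mu$ spans $V_\mu$. By Lemma \ref{key} there is $g\in G$ with $\langle\nu-\la|(1-t)^\la g\,e^\mu\rangle\neq0$. By \rf{bigcell} this means that
$$t^{\nu-\la}\,(1-t)^{\la}\,g\,t^{-\mu}=\gamma_-\gamma_+\ ,\qquad\gamma_\pm\in\G_\pm\ .$$
Consider the rational function
$$\Psi=(1-t)^{-\la}\,t^{\la-\nu}\,\gamma_-=g\,t^{-\mu}\,\gamma_+^{-1}\ .$$
The first expression shows that $\Psi$ is regular outside $0,1,\infty$ and has the form \rf{frame} at $t=1$, with exponent $\la$. The second shows the same at $t=0$, with exponent $\mu$. In the coordinate $s=1/t$ we have $\Psi=s^{\nu}(s-1)^{-\la}\gamma_-$, and $\nu$ is conjugate to $-\nu^*$. So $\Psi$ has the form \rf{frame} at infinity, with exponent $\nu^*$. Thus the triple is solvable.

The case $k<3$ follows by adding zero weights. For $k>3$ we use induction. There is $\kappa\in\Sigma(\la_1,\la_2)$ such that $0\in\Sigma(\kappa,\la_3,\dots,\la_k)$. The tuples $(\la_1,\la_2,\kappa^*)$ and $(\kappa,\la_3,\dots,\la_k)$ are solvable, and Lemma \ref{glue} applies. \qed

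\vskip .2cm
\noindent{\it Proof} of Lemma \ref{key}. Put $\beta=\la+\mu-\nu$ and $l_i=(\la,\alpha_i)$. By fact (a) of Section \ref{secprel} there is a component $Z$ of $\Lag(\beta,\mu)$ with $\ve_i(Z)\leq l_i$ for all $i$. By fact (b) its fundamental class $[Z]$ is a vector of $V_\mu$ of weight $\mu-\beta=\nu-\la$. We show that the form \rf{form} is nonzero on $[Z]$.

We first express the form in terms of homology. By \rf{dim}, the group $H_0(\Lag(\beta,\mu))$ is the part of $\U(\g[t])e^\mu$ of weight $\nu-\la$ and energy $(\nu-\la,\nu-\la)/2$. This group is nonzero, so it is the line $\C e^{\nu-\la}$. The other homology groups of $\Lag(\beta,\mu)$ have greater energy. Therefore the functional $\langle\nu-\la|$ restricts on $H_*(\Lag(\beta,\mu))$ to a nonzero multiple of the degree of zero-cycles.

By \rf{cartan}, the loop $(1-t)^\la$ acts on $H_*(\Lag(\beta,\mu))$ as the cap product with the class
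$$\exp\Bigl(\sum_il_i\sum_{m\geq1}\frac{p_m(M_i)}{m}\Bigr)=c(\E^*)^{-1}\ ,\qquad\text{where}\quad\E=\bigoplus_iM_i^{\oplus l_i}$$
and $c$ is the total Chern class. Up to a nonzero factor, the value of \rf{form} on $[Z]$ is thus the top Segre number
\begin{equation}\label{segre}
\int_Zc(\E)^{-1}\ .
\end{equation}

The bundle $\E$ is a subbundle of the trivial bundle with fibre $F=\bigoplus_i(I_\mu)_i^{\oplus l_i}$. A point of its total space over $Z$ is a submodule $M\in Z$ together with $l_i$ vectors of $M_i$ for each $i$. Forgetting $M$ we obtain a morphism of the varieties of lines
$$f:\ \PP(\E|_Z\oplus\O)\longrightarrow\PP(F\oplus\C)\ .$$
By the definition of Segre classes \cite[Section 3.1]{Fu}, the number \rf{segre} is the top self-intersection number of $f^*\O(1)$.

Since $\ve_i(Z)\leq l_i$, for a general point of the total space the chosen vectors span $M/\operatorname{rad}M$. They then generate $M$ as a $\Pi$-module, and so they determine $M$. Hence $f$ is injective on a dense open subset and is birational onto its image. The number \rf{segre} is the degree of this image, and it is positive. \qed

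\vskip .2cm
\noindent{\it Note.} For $k=3$ all triples of points of $\PP^1$ are equivalent. The equation of the divisor $D$ in Proposition \ref{theta} thus singles out a line in every nonzero weight space of $(V_\la\otimes V_\mu)^{\n_+}$.

\subsection{Least component}\label{secleast}

Denote by $\xi(\la_1,\dots,\la_k)$ the type of the bundle $E(z,g)$ at a general point of $\X$.

\begin{thm}\label{least}
The weight $\xi=\xi(\la_1,\dots,\la_k)$ is the least element of $\Sigma(\la_1,\dots,\la_k)$. That is, $V_\xi$ is a component of $V_{\la_1}\otimes\dots\otimes V_{\la_k}$, and $\xi\leq\kappa$ for every component $V_\kappa$.
\end{thm}
{\it Proof.} Take a flat modification $E$ of type $\xi$ and a coordinate $t$ vanishing at an unmarked point. Let $\Psi_-$ be a frame of $E$ outside this point. Near $t=0$ the constant function $1$ is a frame, so $E$ corresponds to the loop $\Psi_-^{-1}$. Since $-\xi$ is conjugate to $\xi^*$, we can write
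$$\Psi_-^{-1}=\gamma_-\,t^{\xi^*}\gamma_+\ ,\qquad\gamma_\pm\in\G_\pm\ .$$
Modify $E$ at $t=0$, with exponent $\xi^*$ and with $g_0=\gamma_+(0)^{-1}$. The new bundle corresponds to the loop $\gamma_-t^{\xi^*}\gamma_+g_0\,t^{-\xi^*}$. The loop $\gamma_+g_0$ is congruent to $1$ modulo $t$, so it changes $e^{\xi^*}$ only by terms of lower energy. Hence $\langle\xi^*|\gamma_+g_0\,e^{\xi^*}\rangle\neq0$, and the new bundle is trivial by \rf{bigcell}. The tuple $(\la_1,\dots,\la_k,\xi^*)$ is therefore solvable, and $\xi\in\Sigma(\la_1,\dots,\la_k)$ by Theorem \ref{main}.

Now let $\kappa\in\Sigma(\la_1,\dots,\la_k)$. By Theorem \ref{main} a general flat modification with exponents $\la_1,\dots,\la_k,\kappa^*$ has a global frame $\Psi$. Omitting the last point we get a general bundle $E$, of type $\xi$. Let $t$ vanish at the omitted point. Outside this point $\Psi$ is a frame of $E$, and near it $\Psi=g_0t^{-\kappa^*}h$ with $h$ regular. So $E$ corresponds to the loop
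$$\Psi^{-1}=h^{-1}t^{\kappa^*}g_0^{-1}\in\G_+t^{-\kappa}\G_+\ ,$$
and $\xi\leq\kappa$ by \rf{cells}. \qed

\subsection{Functoriality}\label{secfunct}

Let $H$ be a connected complex reductive group. A dominant cocharacter $\la$ of $H$ is the highest weight of an irreducible module $V^H_\la$ over the Langlands dual group of $H$. For a homomorphism $\phi:H\to K$ denote by $\phi_*\la$ the dominant cocharacter of $K$ conjugate to $\phi\circ\la$. In general $\phi$ induces no homomorphism of the dual groups.

\begin{thm}\label{funct}
Let $\phi:H\to K$ be a homomorphism of connected reductive groups, all of whose simple factors are of type $A$, $D$ or $E$. If $V^H_{\la_1}\otimes\dots\otimes V^H_{\la_k}$ contains a nonzero invariant, then so does $V^K_{\phi_*\la_1}\otimes\dots\otimes V^K_{\phi_*\la_k}$.
\end{thm}
{\it Proof.} We first note that the equivalence of (i) and (ii) in Theorem \ref{main} holds for the group $H$, with the modules $V^H_{\la_j}$ and with systems taking values in the Lie algebra of $H$. Indeed, decompose this Lie algebra into its center and its simple ideals. An invariant exists if and only if the central parts of the $\la_j$ have zero sum and an invariant exists for each simple ideal.

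A Fuchsian system decomposes in the same way, and the vanishing of the central sum is the condition for its central part to exist. Since $\exp(2\pi i\la_j)=1$ in $H$, the local monodromies are unipotent. So the monodromy is trivial in $H$ if and only if it is trivial in the adjoint group. By (iii) the same points $z_j$ can be used for all simple ideals. This proves the claim, which applies to $K$ as well.

Now take a system for $H$ with exponents $\la_j$ and a single-valued solution $Y$. The function $\phi(Y)$ is a single-valued solution of a system for $K$ with exponents $\phi_*\la_j$. \qed

\vskip .2cm
Let $R'$ be a closed root subsystem of the root system of $\g$. Denote by $V'_\la$ the irreducible modules over the subalgebra generated by $\h$ and the root vectors of $R'$. Applying the theorem to the corresponding subgroup of $G$ we obtain the following statement, in which the weights need to be dominant only for $R'$.

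\begin{cor}\label{sub}
Let $\la,\mu,\nu\in P$ be dominant for $R'$. If $V'_\nu$ is a component of $V'_\la\otimes V'_\mu$, then $V_{\bar\nu}$ is a component of $V_{\bar\la}\otimes V_{\bar\mu}$.
\end{cor}

\noindent{\it Notes.} 1. For empty $R'$ this is the PRV conjecture for $\g$. The corresponding system has diagonal residues.

\vskip .1cm\noindent
2. For $R'=\{\pm\beta\}$ we find that $\overline{v\la+w\mu-m\beta}\in\Sigma(\la,\mu)$ for all dominant $\la,\mu$, all $v,w\in W$ and all integers $m$ with $0\leq m\leq\min\{(v\la,\beta),(w\mu,\beta)\}$. Unlike \cite{Ku2,MPR}, we need no further condition on the root $\beta$. For non simply laced algebras this is false. If $\g=\mathbf{so}_5$ and $\la=\mu=\beta$ is the dominant short root, then $\la+\mu-\beta$ is the highest weight of $\C^5$, which does not occur in $\C^5\otimes\C^5$.

\vskip .1cm\noindent
3. Any subsystem whose factors are of type $A$, for instance $A_8\subset E_8$, now produces components from Littlewood--Richardson tableaux.

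\subsection{Saturation}\label{secsat}

The proof of the next theorem is a variant of the estimates for the splitting type in isomonodromic families, see \cite{AB,H,LL}.

\begin{thm}\label{sat}
Assume that $0\in\Sigma(N\la_1,\dots,N\la_k)$ for some $N\geq1$. Then the least component of $V_{\la_1}\otimes\dots\otimes V_{\la_k}$ has highest weight $\xi$ with $(\xi,\alpha_i)\leq1$ for all $i$.
\end{thm}
{\it Proof.} By Theorem \ref{least}, the bundle $E=E(z,g)$ has type $\xi$ on a dense open subset $\X^\circ\subset\X$. We may assume that $\X^\circ$ is invariant under translations of the coordinate $t$ and that all marked points are finite. Suppose that $(\xi,\alpha_i)\geq2$.

Let $\omega$ be a positive multiple of $\omega_i$ lying in the root lattice, and let $P_i\subset G$ be the stabilizer of the highest weight line of $V_\omega$. Put $d=(\omega,\xi)>0$. In the vector bundle $E(V_\omega)$ the summand $\O(d)$ occurs once, and all other summands have smaller degree. This line subbundle is therefore canonical and depends algebraically on the point of $\X^\circ$. It defines a section $\psi$ of the bundle $E/P_i$. The normal bundle $\mathcal N$ of this section is the sum of the line bundles $\O(-(\xi,\alpha))$ over the positive roots $\alpha$ which involve $\alpha_i$. All these degrees are at most $-2$, so
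\begin{equation}\label{van}
H^0(\PP^1,\mathcal N\otimes\O(1))=0\ .
\end{equation}

Fix the flags and let the points vary. Outside the marked points $E$ is trivialized, so $\psi$ is a function $\psi(t;z)$ with values in $G/P_i$. Its derivative $\partial\psi/\partial z_a$ is a section of $\mathcal N$ there. Near $z_j$ we have
$$\psi=g_j\,(t-z_j)^{-\la_j}\,\psi_j(t;z)$$
with $\psi_j$ regular. In the frame of $E$ near $z_j$ the derivative equals
$$\frac{\partial\psi_j}{\partial z_a}+\frac{\delta_{aj}}{t-z_a}\,\la_a\cdot\psi_j\ ,$$
where $\la_a$ acts as a vector field on $G/P_i$. Thus $\partial\psi/\partial z_a$ has at most one pole, a simple pole at $z_a$, and it vanishes by \rf{van}. On the other hand, $\psi$ is canonical, so it is invariant under the simultaneous translation of $t$ and of all the $z_a$. Hence $\partial\psi/\partial t=0$, and the subbundle $\O(d)$ is spanned by a constant vector $v\in V_\omega$.

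The degree of the line subbundle spanned by $v$ is
$$d=\sum_j\min\{(\la_j,\eta)\ :\ g_j^{-1}v\ \text{has a nonzero component of weight}\ \eta\}\ .$$
Consider the flat modification with the same points and flags and with the exponents $N\la_j$. In its associated vector bundle $v$ spans a line subbundle of degree $Nd>0$. So this modification is nontrivial at every point of $\X^\circ$, which contradicts Theorem \ref{main}. \qed

\begin{cor}\label{near}
Let $\la,\mu,\nu$ be dominant weights with $N\nu\in\Sigma(N\la,N\mu)$ for some $N\geq1$. Then $V_\la\otimes V_\mu$ has a component $V_{\nu'}$ such that $\nu'-\nu$ lies in the convex hull of $W\rho$.
\end{cor}
{\it Proof.} Let $\xi=\xi(\la,\mu,\nu^*)$. The module $V_\xi$ occurs in $V_{\nu'}\otimes V_{\nu^*}$ for some $\nu'\in\Sigma(\la,\mu)$. Then $V_{\nu'}$ occurs in $V_\nu\otimes V_\xi$, so $\nu'-\nu$ is a weight of $V_\xi$. By Theorem \ref{sat} the weight $\rho-\xi$ is dominant. Hence $\xi$, and with it every weight of $V_\xi$, lies in the convex hull of $W\rho$. \qed

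\vskip .2cm
\noindent{\it Note.} The saturation conjecture \cite{KM0} asserts that $\xi=0$ in Theorem \ref{sat} whenever $\sum_j\la_j$ lies in the root lattice. By Theorem \ref{main} this is equivalent to the solvability of the tuple $(\la_1,\dots,\la_k)$. Our argument leaves finitely many possible values of $\xi$ for each $\g$. It does not exclude the nonzero ones, since \rf{van} fails when $(\xi,\alpha_i)=1$.

\subsubsection*{Appendix. The case $\g=\mathbf{sl}_2$}

Let $\la=l\omega$, $\mu=m\omega$ and $\nu=(l+m-2b)\omega$, with $0\leq b\leq m$. The variety $\Lag(b\alpha,\mu)$ is the Grassmannian of $b$-dimensional subspaces of $\C^m$, and $\E$ is the sum of $l$ copies of the tautological bundle. By the Cauchy identity, the number \rf{segre} is the value at $(1,\dots,1)\in\C^l$ of the Schur polynomial of the rectangle with $b$ rows and $m-b$ columns:
$$\prod_{i=1}^{b}\ \prod_{j=1}^{m-b}\ \frac{l-b+i+j-1}{i+j-1}\ .$$
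For $b\leq l$ this is the number of plane partitions in a box with sides $b$, $m-b$ and $l-b$. For $l<b<m$ it vanishes, and for $l<b=m$ the weight $\nu$ is not dominant. So the triple $(\la,\mu,\nu)$ is solvable exactly in the Clebsch--Gordan range.

\end{document}
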